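# The two-phase problem for elliptic measure: two operators, square Dini coefficients, and a Wiener-type characterization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take two arbitrary disjoint domains in $\mathbb R^{n+1}$, $n\ge2$, each with its own divergence form elliptic operator. On the set of boundary points where the mean oscillation of the coefficients is square Dini, the common part of the two elliptic measures is equivalent to $\mathcal H^n$ restricted to an explicit rectifiable set. This set consists of the vertices of double cones in which the complements of the domains are thin. The square Dini condition is sharp, and the characterization is new even for harmonic measure.

## 1. Introduction

Throughout, $n\ge 2$, $d=n+1$, and $\Omega_1,\Omega_2\subset\mathbb R^d$ are disjoint connected open sets. No regularity or boundedness is assumed. A measurable real matrix function $A$, not necessarily symmetric, is *elliptic* if $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|A\xi|\le\Lambda|\xi|$.

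Let $A_i$ be elliptic on $\Omega_i$, and let $\omega_i$ be the elliptic measure of $-\operatorname{div}(A_i\nabla)$ in $\Omega_i$ with pole $p_i$. We write $\sim$ for mutual absolute continuity, and $\omega_1\wedge\omega_2$ for the largest measure below both $\omega_1$ and $\omega_2$.

### Known results

**Harmonic measure.** Azzam, Mourgoglou, Tolsa and Volberg [AMTV], building on [KPT, AMT], proved the following. If $\omega_1|_F\sim\omega_2|_F$, then $F$ has an $n$-rectifiable subset of full $\omega_i$-measure on which $\omega_i\sim\mathcal H^n$. Their theorem does not say geometrically where the two measures are equivalent. Such a characterization was known in the plane, in terms of capacities in double cones (Bishop [B]). In higher dimensions it was known under the capacity density condition, in terms of tangent points [AMT].

**One operator on both sides.** Azzam and Mourgoglou [AzM] proved flatness of tangent measures for VMO-type coefficients. Puliatti [Pu] proved rectifiability for Hölder coefficients. The best rectifiability result I know of is by Merlo, Mourgoglou and Puliatti [MMP], for bounded Wiener regular domains. Its hypotheses include the double Dini condition
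$$\int_0^1 \mathrm w_A(r)\log\frac1r\,\frac{dr}r<\infty ,\tag{1.1}$$
where $\mathrm w_A(r)$ is the supremum of the $L^1$ mean oscillation of $A$ over all balls of radius $r$.

**Two operators.** Goering and Skorobogatova [GS] treated complementary NTA domains and symmetric quasicontinuous coefficients. They proved that the set of mutual absolute continuity has, up to a null set, flat tangent measures and dimension $n$. They conjectured that the conclusion of [AMTV] also holds for two operators [GS, §1.2].

### New results

For $x\in\partial\Omega_1\cap\partial\Omega_2$, put
$$\operatorname{osc}_i(x,r)^2=\inf_{\bar A\text{ constant}}\ r^{-d}\int_{B(x,r)\cap\Omega_i}|A_i-\bar A|^2,\qquad \operatorname{osc}=\operatorname{osc}_1+\operatorname{osc}_2 ,$$
using the Hilbert–Schmidt norm. Define
$$S=\Big\{x\in\partial\Omega_1\cap\partial\Omega_2:\ \int_0^1\operatorname{osc}(x,r)^2\,\frac{dr}r<\infty\Big\}.$$
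This condition is pointwise. It imposes no relation between $A_1$ and $A_2$, and it does not force the averages of $A_i$ to converge at $x$.

Let $\operatorname{Cap}$ be Newtonian capacity. A closed set $F$ is *thin* at $x$ if
$$\sum_{k\ge0}2^{k(n-1)}\operatorname{Cap}\big(F\cap\overline B(x,2^{-k})\big)<\infty .$$
By subadditivity, one may use closed dyadic annuli instead of balls. For $|e|=1$ and $0<\gamma<1$, let $\Gamma(e,\gamma)=\{y:y\cdot e\ge\gamma|y|\}$. Let $W$ be the set of $x\in\partial\Omega_1\cap\partial\Omega_2$ such that, for some cone $\Gamma=\Gamma(e,\gamma)$,
$$(x+\Gamma)\setminus\Omega_1\quad\text{and}\quad(x-\Gamma)\setminus\Omega_2\quad\text{are thin at }x.\tag{1.2}$$
This is the analogue of Bishop's weak double cone condition. The set $W$ does not depend on the operators.

**Theorem 1.** *The set $W$ is Borel and is contained in countably many $n$-dimensional Lipschitz graphs, and*
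$$(\omega_1\wedge\omega_2)|_S\ \sim\ \mathcal H^n|_{W\cap S}.$$
*Moreover, at $\mathcal H^n$-a.e. $x\in W\cap S$ there is a unit vector $e$ for which (1.2) holds for every $\gamma\in(0,1)$.*

The following is immediate.

**Corollary 2.** *Let $F\subset S$ be Borel.*

*(a) If $\omega_1|_F\sim\omega_2|_F$, then $\omega_i(F\setminus W)=0$, and $\omega_1\sim\omega_2\sim\mathcal H^n$ on the $n$-rectifiable set $F\cap W$.*

*(b) $\omega_1|_F\perp\omega_2|_F$ if and only if $\mathcal H^n(F\cap W)=0$.*

*In particular, the harmonic measures of two disjoint domains in $\mathbb R^{n+1}$ are mutually singular if and only if $\mathcal H^n(W)=0$.*

Since $\operatorname{osc}(x,r)^2\le C\mathrm w_A(r)$, part (a) contains the qualitative two-phase theorems of [AMTV, Pu, MMP]. It also gives the conclusion conjectured in [GS], in arbitrary domains, under the square Dini condition. Part (b) extends Bishop's characterization to all dimensions, with no capacity density condition.

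Both absolute continuity and rectifiability fail beyond the square Dini class.

**Theorem 3.** *Let $\vartheta:(0,\infty)\to(0,1]$ be nondecreasing, with $\vartheta(0+)=0$, $\vartheta(r)/\sqrt r$ nonincreasing, and $\int_0^1\vartheta(r)^2\,dr/r=\infty$. There are complementary NTA domains and a continuous symmetric elliptic matrix $A$ on $\mathbb R^d$, with $|A(y)-I|\le\vartheta(\operatorname{dist}(y,\partial\Omega_1))$, such that $\omega_1\sim\omega_2$ for $A_1=A_2=A$. One can arrange either of the following:*

*(i) the domains are half-spaces and $\omega_i\perp\mathcal H^n$;*

*(ii) $\omega_i$ vanishes on every set of $\sigma$-finite $\mathcal H^n$ measure.*

For oscillations of size $(\log 1/r)^{-a}$, condition (1.1) requires $a>2$. Theorem 1 covers all $a>1/2$, and its conclusion can fail for $a=1/2$. Theorem 3 also shows that continuity of the coefficients alone is not enough for the conjecture in [GS].

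### Method

The earlier higher-dimensional proofs of rectifiability use singular integrals and the Alt–Caffarelli–Friedman formula. We use neither. With $u_i$ the Green functions, we study the excess
$$\operatorname{Ex}(x,r)=\inf_{a_1,a_2>0,\ |e|=1}\ r^{-d/2}\,\|\nabla(a_1u_1-a_2u_2)-e\|_{L^2(B(x,r))}.$$
A tangent measure argument in the spirit of [KPT] finds one scale at which it is small (§3). A De Giorgi-type argument shows that it then decays, up to errors (§4).

The main point is that the errors are controlled by the martingale differences of $d\omega_1/d(\omega_1+\omega_2)$, which are square summable (§5). So the excess is square summable too. This gives rectifiability through a theorem of Azzam, Tolsa and Toro, and it gives the Wiener series directly. The converse is an almost everywhere Hopf lemma (§6).

## 2. Preliminaries

Balls are open and $B_r=B(0,r)$. Constants $C,c$ depend on $d$ and $\Lambda$ unless stated otherwise. Constants $C_x$ may also depend on the point $x$, but never on the scale. We use the De Giorgi–Nash–Moser estimates freely.

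### Green functions

For $\psi\in C_c^\infty(\mathbb R^d)$, the number $\int\psi\,d\omega_i$ is the value at $p_i$ of the variational solution with boundary data $\psi$, and zero data at infinity. For the Laplacian this is the usual harmonic measure, with any mass at infinity discarded.

Let $u_i=G_i(p_i,\cdot)$ be the Green function, extended by zero. It solves the transposed equation. Our hypotheses are invariant under transposition, so from now on we write $A_i$ for $A_i^T$.

We use the following standard facts, which need no boundary regularity [GW, HK]. The function $u_i$ is a positive solution in $\Omega_i\setminus\{p_i\}$. For $\psi\in C^1_c(\mathbb R^d\setminus\{p_i\})$ we have $\psi u_i\in W_0^{1,2}(\Omega_i\setminus\{p_i\})$, and Green's representation formula gives
$$\int\psi\,d\omega_i=-\int A_i\nabla u_i\cdot\nabla\psi .$$

A *pair* in a ball $U$ consists of elliptic matrices $A_1,A_2$ on $U$ and functions $0\le u_1,u_2\in W^{1,2}(U)$ such that $u_1u_2=0$, the distributions $\mu_i=\operatorname{div}(A_i\nabla u_i)$ are nonnegative measures, and
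$$\langle\mu_i,\psi u_k\rangle=0\qquad(\psi\in C_c^1(U),\ i,k\in\{1,2\}).\tag{2.1}$$
Here $\langle\mu_i,f\rangle=-\int A_i\nabla u_i\cdot\nabla f$ for $f\in W_0^{1,2}(U)$.

The Green functions form a pair in every ball whose closure avoids the poles, however $A_i$ is extended outside $\Omega_i$. Indeed, (2.1) for $i=k$ is the equation, and for $i\ne k$ the integrand vanishes a.e. For $a_1,a_2>0$, the *rescaled pair at $(x,r)$* has functions, matrices and measures
$$a_ir^{-1}u_i(x+r\,\cdot),\qquad A_i(x+r\,\cdot),\qquad a_ir^{-n}\omega_i(x+r\,\cdot).$$

### Two lemmas

The first is a variant of Bourgain's estimate and of [AMTV, Lemma 3.3].

**Lemma 2.1.** *Let $0\le v\in W^{1,2}(B_{2r})$ and $\nu=\operatorname{div}(A\nabla v)\ge0$. Put*
$$M(r)=\operatorname*{ess\,sup}_{B_r}v,\qquad N(r)=r^{1-n}\nu(B_r),\qquad V(r)=\frac{|\{v>0\}\cap B_r|}{|B_r|}.$$
*Then:*

*(a) $N(r/2)\le CV(r)M(r)$;*

*(b) $(1-V(r))M(r)\le CN(2r)$;*

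*(c) $M(r)\le CM(r/4)+CN(2r)$.*

*Proof.* Take $r=1$. By a cutoff, Cauchy–Schwarz and Caccioppoli's inequality,
$$\nu(B_{1/2})\le C\int_{B_{3/4}}|\nabla v|\le CV(1)^{1/2}\|v\|_{L^2(B_1)}\le CV(1)M(1).$$
This is (a).

Let $H=v+P$ solve $\operatorname{div}(A\nabla H)=0$ in $B_2$, with $P\in W_0^{1,2}(B_2)$. Then $P\ge0$. Testing with the bounded solution $\phi\in W_0^{1,2}(B_2)$ of $-\operatorname{div}(A^T\nabla\phi)=1$ gives $\int P\le C\nu(B_2)$. By Harnack's inequality, $M(1)\le C(v+P)$ a.e. in $B_1$. Integrate this over $\{v=0\}\cap B_1$ to get (b), and over $B_{1/4}$ to get (c). ∎

**Lemma 2.2.** *Let $D^j\to D$ a.e. in a ball $U$, with uniform ellipticity constants. Let $f_j\rightharpoonup f$ in $W^{1,2}(U)$ and $0\le\phi\in C_c^1(U)$. If*
$$\int D^j\nabla f_j\cdot\nabla(\phi f_j)\to\int D\nabla f\cdot\nabla(\phi f),$$
*then $\int\phi|\nabla(f_j-f)|^2\to0$.*

*Proof.* We have $D^j\nabla f_j\rightharpoonup D\nabla f$ and $f_j\to f$ in $L^2$. So the hypothesis says that $\int\phi D^j\nabla f_j\cdot\nabla f_j\to\int\phi D\nabla f\cdot\nabla f$. Expanding the product gives $\int\phi D^j\nabla(f_j-f)\cdot\nabla(f_j-f)\to0$. ∎

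### A rectifiability criterion

For a Radon measure $\nu$, let
$$\alpha_\nu(x,r)=\frac1{r\,\nu(B(x,r))}\inf_{c\ge0,\,V}\ \sup_\psi\Big|\int\psi\,d(\nu-c\mathcal H^n|_V)\Big|,$$
where $V$ ranges over affine hyperplanes and $\psi$ over $1$-Lipschitz functions supported in $B(x,r)$.

**Theorem A** ([ATT, first main theorem]). *Suppose that, for every $x$ in a Borel set $F$,*
$$\int_0^1\alpha_\nu(x,r)^2\frac{dr}r<\infty\qquad\text{and}\qquad\limsup_{r\to0}\frac{\nu(B(x,2r))}{\nu(B(x,r))}<\infty .$$
*Then $\nu|_F\ll\mathcal H^n$, and $\nu|_F$ is carried by countably many Lipschitz images of $\mathbb R^n$.*

## 3. One flat scale

Put
$$\mu=\omega_1+\omega_2,\qquad h=\frac{d\omega_1}{d\mu}\in[0,1],\qquad E=\{x\in S:0<h(x)<1\},$$
with $h$ Borel. Then $(\omega_1\wedge\omega_2)|_S\sim\mu|_E$.

Let $\operatorname{Tan}(\mu,x)$ be the set of nonzero Radon measures that are weak limits of $c_j\mu(x+r_j\,\cdot)$, with $c_j>0$ and $r_j\to0$. Call $x\in E$ *typical* if:

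- **(T1)** $\int_{B(x,r)}|h-h(x)|\,d\mu=o\big(\mu(B(x,r))\big)$ as $r\to0$;
- **(T2)** $\liminf_{r\to0}r^{-d}\mu(B(x,r))>0$;
- **(T3)** $\operatorname{Tan}(\mu,x)\ne\emptyset$, and $\operatorname{Tan}(\nu,y)\subset\operatorname{Tan}(\mu,x)$ whenever $\nu\in\operatorname{Tan}(\mu,x)$ and $y\in\operatorname{supp}\nu$.

By the differentiation theorems, [Pr, Theorem 2.5] and [M, Theorem 14.16], $\mu$-a.e. point of $E$ is typical.

For $s\le r$ we have
$$\operatorname{osc}(x,s)\le(r/s)^{d/2}\operatorname{osc}(x,r),\qquad \operatorname{Ex}(x,s)\le(r/s)^{d/2}\operatorname{Ex}(x,r).\tag{3.1}$$
In particular, for $x\in S$ we have $\sum_k\operatorname{osc}(x,2^{-k})^2<\infty$ and $\operatorname{osc}(x,r)\to0$.

**Lemma 3.1.** *If $x$ is typical, there is $K=K(x)$ such that, for all small $r$ and $i=1,2$,*
$$\sup_{B(x,r)}u_i\le Kr^{1-n}\omega_i(B(x,2r)).$$

*Proof.* By symmetry take $i=1$. Let $M_i,N_i,V_i$ be the quantities of Lemma 2.1 for $u_i$, centered at $x$. By (T1), $N_1$ and $N_2$ are comparable at all small scales.

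Put $q(r)=N_1(2r)/M_1(r)$. Suppose $q(r)\le q_0$ at one such scale, where $q_0=q_0(x)$ is small. By (b) for $u_1$,
$$V_2(r)\le1-V_1(r)\le Cq(r)\le1/2 .$$
Then (a) and (b) for $u_2$ give $N_2(r/2)\le Cq(r)N_2(2r)$, and so
$$N_1(r/2)\le C_x\,q(r)N_1(2r).\tag{3.2}$$
By (c), $M_1(r)\le CM_1(r/4)$. Therefore $q(r/4)\le C_xq(r)^2\le q(r)/2$.

Iterating gives $q(4^{-k}r)\to0$. By (3.2), $N_1(2\cdot4^{-k}r)$ then decays faster than every geometric sequence, contradicting (T2). So $q>q_0$ at all small scales. ∎

The next lemma uses Caffarelli's touching ball idea [CS]. See [AnM, GS] for related statements about this equation.

**Lemma 3.2.** *Let $\bar A_1,\bar A_2$ be constant elliptic matrices. Suppose that $0\le v_i\in W^{1,2}_{\rm loc}(\mathbb R^d)$, $v_1v_2=0$, and $\operatorname{div}(\bar A_i\nabla v_i)=\nu$ for $i=1,2$, where $\nu$ is a nonzero nonnegative measure. Then $\mathcal H^n|_V\in\operatorname{Tan}(\nu,y)$ for some $y\in\operatorname{supp}\nu$ and some hyperplane $V\ni0$.*

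*Proof.* After symmetrizing the matrices and changing variables linearly, assume $\bar A_2=I$. The function $v=v_1-v_2$ solves the elliptic equation whose matrix is $\bar A_1$ on $\{v>0\}$ and $I$ elsewhere. So $v$ is continuous, $v_1=v^+$ and $v_2=v^-$. If $v(y)=0$, Harnack's inequality gives
$$\sup_{B(y,r)}v^\pm\le C\sup_{B(y,2r)}v^\mp .\tag{3.3}$$

Since $\nu\neq0$, the function $v$ takes both signs. So some ball in $\{v>0\}$ has a zero $y$ of $v$ on its boundary. We may assume this ball is $B_1$. In the rest of this proof, constants may depend on $v$.

In $B_1$ we have $v_2=0$, hence $\nu=0$. Hopf's lemma gives $\sup_{B(y,r)}v_1\ge cr$. Comparing the subharmonic function $v_2$ with $C(1-|z|^{2-d})$ in $B_3\setminus B_1$ gives $v_2\le C(|z|-1)^+$ in $B_3$. With (3.3), we obtain
$$cr\le\sup_{B(y,r)}v_2\le\sup_{B(y,r)}|v|\le Cr\qquad(0<r\le1).\tag{3.4}$$

The function $P(z)=(|z|^2-1)|z-y|^{-d}$ is harmonic away from $y$ and nonnegative on $\operatorname{supp}\nu\setminus\{y\}$. Let $\chi\ge0$ be a standard cutoff, equal to $1$ for $2\rho\le|z-y|\le1/2$ and supported in $\rho\le|z-y|\le1$. By (3.4),
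$$\int\chi P\,d\nu=\int v_2\,(2\nabla\chi\cdot\nabla P+P\Delta\chi)\le C$$
uniformly in $\rho$. Hence
$$\int_{0<|z-y|<1/2}P\,d\nu<\infty.\tag{3.5}$$

By (3.4) and the Hölder estimate for $v$, some sequence $r_j^{-1}v_2(y+r_j\,\cdot)$ with $r_j\to0$ converges locally uniformly. The limit $w\ge0$ is not identically zero, has at most linear growth, and vanishes on $\{z\cdot y\le0\}$. Also $r_j^{-n}\nu(y+r_j\,\cdot)\rightharpoonup\Delta w$.

If $F\subset\{z\cdot y>0\}$ is compact, then $P\ge c_Fr^{-n}$ on $y+rF$. So (3.5) gives $r^{-n}\nu(y+rF)\to0$, and $w$ is harmonic in $\{z\cdot y>0\}$. By reflection and Liouville's theorem, $w=c\,(z\cdot y)^+$ with $c>0$. Thus $\Delta w=c\mathcal H^n|_{y^\perp}$. ∎

**Lemma 3.3.** *If $x$ is typical, then $\liminf_{r\to0}\operatorname{Ex}(x,r)=0$.*

*Proof.* Let $\nu=\lim c_j\mu(x+r_j\,\cdot)$ be any tangent measure. Consider the rescaled pairs $(u_i^j,A_i^j,\mu_i^j)$ at $(x,r_j)$ with
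$$a_1=\frac{c_jr_j^n}{h(x)},\qquad a_2=\frac{c_jr_j^n}{1-h(x)}.$$
By (T1), $\mu_i^j\rightharpoonup\nu$ for both $i$. By Lemma 3.1 and Caccioppoli's inequality, $u_i^j$ is bounded in $W^{1,2}_{\rm loc}$.

Choose $R_j\to\infty$ so slowly that $R_jr_j\to0$ and $R_j^{d/2}\operatorname{osc}(x,R_jr_j)\to0$. At step $j$, extend $A_i$ outside $\Omega_i$ by its mean over $\Omega_i\cap B(x,R_jr_j)$. Along a subsequence, $A_i^j$ converges a.e. to a constant elliptic matrix $\bar A_i$, and $u_i^j\to v_i$ weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The limits satisfy the hypotheses of Lemma 3.2.

By that lemma and (T3), we may run this construction again with $\nu=\mathcal H^n|_V$. In each half-space bounded by $V$, each $v_i$ is now either positive or identically zero. Neither $v_i$ vanishes everywhere, and $v_1v_2=0$. So for a suitable unit normal $e$ to $V$, $v_1$ vanishes on $\{y\cdot e<0\}$ and $v_2$ vanishes on $\{y\cdot e>0\}$.

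Put $m_i=\bar A_ie\cdot e$. The function $m_1v_1-(y\cdot e)^+$ is an entire solution of a constant coefficient elliptic equation, and it vanishes on a half-space. By analyticity it is zero. Likewise $m_2v_2=(y\cdot e)^-$.

Lemma 2.2 applies to $u_i^j$. The integrals in its hypothesis vanish by (2.1), and the limiting integral is $-\int\phi v_i\,d\nu=0$. Thus $\nabla(m_1u_1^j-m_2u_2^j)\to e$ in $L^2(B_1)$. ∎

## 4. Decay of the excess

In this section $(u_i,A_i,\mu_i)$ is a pair in $B_1$, $e$ is a unit vector, and $\bar A_1,\bar A_2$ are constant elliptic matrices. Set
$$u=u_1-u_2,\qquad\varepsilon=\|\nabla u-e\|_{L^2(B_1)},\qquad\beta=\sum_i\|A_i-\bar A_i\|_{L^2(B_1)},\qquad m_i=\bar A_ie\cdot e .$$
Let $b$ be the mean of $u$ on $B_1$, and put $\ell(y)=y\cdot e+b$ and $w=u-\ell$. By Poincaré's inequality, $\|w\|_{W^{1,2}(B_1)}\le C\varepsilon$.

Call the pair *$K$-centered* if
$$\operatorname*{ess\,sup}_{B_s}u_i\le Ks^{1-n}\mu_i(B_{2s})\qquad(0<s\le1/4,\ i=1,2).$$

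**Lemma 4.1.** *(a) If $\varepsilon\le1$ and $\psi$ is $1$-Lipschitz and supported in $B_{1/2}$, then*
$$\Big|\int\psi\,d\mu_i-m_i\int_{\{\ell=0\}}\psi\,d\mathcal H^n\Big|\le C(\varepsilon+\beta).$$

*(b) For a sequence of $K$-centered pairs with $\varepsilon_j+\beta_j\to0$, we have $b_j\to0$. Suppose also that $e_j\to e$ and $\bar A_i^j\to\bar A_i$, and put $t=y\cdot e$. Then:*

- *$u_1^j\to t^+$ and $u_2^j\to t^-$ in $W^{1,2}(B_1)$;*
- *$\mathbf 1_{\{u^j>0\}}\to\mathbf 1_{\{t>0\}}$ in measure;*
- *$\mu_i^j\rightharpoonup m_i\mathcal H^n|_{e^\perp}$ in $B_{1/2}$.*

*Proof.* (a) Take $i=1$; the other case is symmetric. We have
$$\nabla u_1-\nabla\ell^+=\mathbf 1_{\{u>0\}}\nabla w+(\mathbf 1_{\{u>0\}}-\mathbf 1_{\{\ell>0\}})\,e,$$
and the last term vanishes outside $Z=\{|\ell|\le|w|\}$.

The centered cylinder with axis $e$, radius $1/2$ and height $1$ lies between $B_{1/2}$ and $B_1$. For almost every unit segment $I$ in it parallel to $e$,
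$$\mathcal H^1(Z\cap I)\le2\sup_I|w|\le2\int_I(|w|+|\nabla w|).$$
So $|Z\cap B_{1/2}|\le C\varepsilon$, and $\|\nabla u_1-\nabla\ell^+\|_{L^1(B_{1/2})}\le C\varepsilon$. Hence
$$\|A_1\nabla u_1-\bar A_1\nabla\ell^+\|_{L^1(B_{1/2})}\le C(\varepsilon+\beta).$$
Since $\operatorname{div}(\bar A_1\nabla\ell^+)=m_1\mathcal H^n|_{\{\ell=0\}}$, (a) follows.

(b) Suppose that $b_j\ge4s$ along a subsequence, for some $s\in(0,1/8)$. By (a), $\mu_1^j(B_{2s})\to0$, so $u_1^j\to0$ in $L^\infty(B_s)$. But $u_1^j\ge3s+w_j$ on $B_s$, and $w_j\to0$ in $L^2$. This is a contradiction. The case $b_j\le-4s$ is symmetric, so $b_j\to0$.

The remaining statements follow from (a) and from $u^j\to t$ in $W^{1,2}(B_1)$. ∎

We now measure how far $\mu_1$ and $\mu_2$ are from being proportional. Let $\mathcal F$ be the set of functions
$$f=\psi_0+\psi_1u_1+\psi_2u_2,\qquad\psi_k\in C_c^1(B_{1/2}),\quad|\nabla\psi_k|\le1 .$$
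By (2.1), $\langle\mu_i,f\rangle=\int\psi_0\,d\mu_i$. We say the pair has *defect at most $\delta$* if, for some $\lambda\in\mathbb R$,
$$|\langle\mu_1-\lambda\mu_2,f\rangle|\le\delta\|\nabla f\|_2+\delta^2\qquad\text{for all }f\in\mathcal F.\tag{4.1}$$

**Proposition 4.2.** *There is $\theta=\theta(d,\Lambda)\in\{2^{-2},2^{-3},\dots\}$, and for each $K$ there are $\eta\in(0,1)$ and $C_K$, with the following property. If a $K$-centered pair has $\varepsilon\le\eta$ and defect at most $\delta$, then for some $a_1,a_2>0$ and $|e'|=1$,*
$$\theta^{-d/2}\|\nabla(a_1u_1-a_2u_2)-e'\|_{L^2(B_\theta)}\le\tfrac12\varepsilon+C_K(\beta+\delta).$$

*Proof.* The value of $\theta$ is fixed in Step 3. Suppose that for each $j$ there is a counterexample with $\varepsilon_j\le1/j$ and $C_K=j$. The choice $a_i=1$, $e'=e$ shows that $\varepsilon_j>0$ and $\beta_j+\delta_j=o(\varepsilon_j)$.

After rotations and passing to a subsequence, $e$ is fixed and $\bar A_i^j$ converges, so Lemma 4.1(b) applies. We often omit the index $j$.

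*Step 1: an equation for $w$.* The constant matrix $T_i=e(\bar A_ie)^T-(\bar A_ie)e^T$ is antisymmetric, so $\operatorname{div}(T_i\nabla u_i)=0$. Put
$$D_i=\frac{A_i+T_i}{m_i},\qquad D=D_1\mathbf 1_{\{u>0\}}+D_2\mathbf 1_{\{u\le0\}}.$$
These matrices are elliptic with a constant depending only on $\Lambda$. Since $(\bar A_i+T_i)e=m_ie$, we have $\|De-e\|_2\le C\beta$. With $\lambda$ as in (4.1) and a suitable $\tau\in\mathbb R$,
$$\operatorname{div}(D\nabla u)=\frac{\mu_1}{m_1}-\frac{\mu_2}{m_2}=\frac{\mu_1-\lambda\mu_2}{m_1}+\tau\frac{\mu_2}{m_2}.$$
Therefore, for $f\in\mathcal F$,
$$\Big|\int D\nabla w\cdot\nabla f-\tau\int D_2\nabla u_2\cdot\nabla f\Big|\le C(\beta+\delta)\|\nabla f\|_2+C\delta^2.\tag{4.2}$$

*Step 2: linearization.* Along a subsequence, $D^j\to D^\infty$ a.e., where $D^\infty$ is constant on each side of $\{t=0\}$. Also $D_2^j\nabla u_2^j\to D^\infty\nabla t^-=\nabla t^-$ in $L^2$.

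Test (4.2) with a fixed nonnegative bump $\psi$ with $\psi(0)>0$. The integral multiplying $\tau$ tends to $-\int_{e^\perp}\psi\,d\mathcal H^n\ne0$. So $|\tau_j|\le C\varepsilon_j$ for large $j$. We may therefore assume that $\tau_j/\varepsilon_j\to\tau_\infty$ and that $g_j=w_j/\varepsilon_j\rightharpoonup g$ in $W^{1,2}(B_1)$, with $|\tau_\infty|+\|g\|_{W^{1,2}}\le C$.

Dividing (4.2) by $\varepsilon_j$ and letting $j\to\infty$ gives
$$\int D^\infty\nabla g\cdot\nabla f=\tau_\infty\int D^\infty\nabla t^-\cdot\nabla f\tag{4.3}$$
for $f\in C_c^1(B_{1/2})$, and hence for all $f\in W_0^{1,2}(B_{1/2})$.

Let $0\le\phi\in C_c^1(B_{1/2})$ equal $1$ on $B_{1/4}$. Since $b_j$ is bounded, a fixed multiple of $\phi w=\phi u_1-\phi u_2-\phi\ell$ belongs to $\mathcal F$. For this test function the right side of (4.2) is $o(\varepsilon_j^2)$. Dividing by $\varepsilon_j^2$ and using (4.3), we get
$$\int D^j\nabla g_j\cdot\nabla(\phi g_j)\to\tau_\infty\int D^\infty\nabla t^-\cdot\nabla(\phi g)=\int D^\infty\nabla g\cdot\nabla(\phi g).$$
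By Lemma 2.2, $\nabla g_j\to\nabla g$ in $L^2(B_{1/4})$.

*Step 3: regularity of the limit.* By (4.3), $g-\tau_\infty t^-$ solves the homogeneous equation with matrix $D^\infty$ in $B_{1/2}$. This matrix is invariant under translations in $e^\perp$. Difference quotients therefore give interior $W^{1,2}$ bounds for tangential derivatives of all orders. The constant coefficient equation on each side then bounds the remaining derivatives.

So in $B_{1/4}$ the function $g$ is continuous, and it is smooth up to $\{t=0\}$ from each side, with bounds depending only on $d$ and $\Lambda$. Thus there are $\xi\perp e$ and $s_1,s_2\in\mathbb R$ such that
$$R=\nabla g-\xi-s_1\nabla t^++s_2\nabla t^-\quad\text{satisfies}\quad|R(y)|\le C_0|y|\ \text{ a.e. in }B_{1/4},$$
where $C_0=C_0(d,\Lambda)$. Fix $\theta$ with $C_0|B_1|^{1/2}\theta\le1/4$.

Take $a_i=1-\varepsilon_js_i$ and $e'=(e+\varepsilon_j\xi)/|e+\varepsilon_j\xi|=e+\varepsilon_j\xi+O(\varepsilon_j^2)$. Then
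$$\varepsilon_j^{-1}\big(\nabla(a_1u_1^j-a_2u_2^j)-e'\big)\to R\quad\text{in }L^2(B_{1/4}).$$
Since $\theta^{-d/2}\|R\|_{L^2(B_\theta)}\le1/4$, the conclusion holds for large $j$. This is a contradiction. ∎

## 5. Square summability and its consequences

We return to the Green functions. Let $x$ be typical and $r$ small. In a rescaled pair at $(x,r)$, let $\bar A_i$ be the mean of $A_i$ over $\Omega_i\cap B(x,r)$, and extend $A_i$ by $\bar A_i$ outside $\Omega_i$. Then $\beta=\operatorname{osc}(x,r)$. By Lemma 3.1, the pair is $K(x)$-centered.

Let $\delta(x,r)$ be the infimum of the numbers $\delta$ such that every rescaled pair at $(x,r)$ with $\varepsilon\le1$ for some $e$ has defect at most $\delta$. Proposition 4.2 gives $\eta_x>0$ such that
$$\operatorname{Ex}(x,r)<\eta_x\ \Longrightarrow\ \operatorname{Ex}(x,\theta r)\le\tfrac12\operatorname{Ex}(x,r)+C_x\big(\operatorname{osc}(x,r)+\delta(x,r)\big).\tag{5.1}$$

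In a pair with $\varepsilon\le1$, both gradients are bounded in $L^2(B_1)$, so $\mu_i(B_{1/2})\le C$. By (T1), this gives
$$a_i\le\frac{C_x\,r^n}{\mu(B(x,r/2))}.\tag{5.2}$$
For $0<c<1$ we have $(1-c)\omega_1-c\,\omega_2=(h-c)\mu$. So, with $\lambda=a_1c/(a_2(1-c))$ and $f\in\mathcal F$,
$$|\langle\mu_1-\lambda\mu_2,f\rangle|\le\frac{C_x}{(1-c)\,\mu(B(x,r/2))}\Big|\int\psi_0\Big(\frac{z-x}r\Big)(h(z)-c)\,d\mu(z)\Big|.\tag{5.3}$$

We use (5.1) twice. A crude bound on the defect first gives growth estimates. These then give a square summable bound.

**Lemma 5.1.** *If $x$ is typical, then as $r\to0$,*
$$\operatorname{Ex}(x,r)\to0\qquad\text{and}\qquad\frac{\omega_i(B(x,2r))}{\omega_i(B(x,r))}\to2^n .$$

*Proof.* By (5.3) with $c=h(x)$ and by (T1), $\delta(x,r)\to0$. By Lemma 3.3, there is $r_0$ with $\operatorname{Ex}(x,r_0)<\eta_x$ such that the error term in (5.1) is less than $\eta_x/2$ for all $r\le r_0$.

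By induction, $\operatorname{Ex}(x,\theta^kr_0)<\eta_x$ for all $k$. Then (5.1) shows that this sequence tends to $0$, and (3.1) gives the first claim.

Given any $r_j\to0$, choose rescaled pairs at $(x,8r_j)$ with $\varepsilon_j\to0$. By Lemma 4.1(b), $\mu_i^j(B_{1/4})/\mu_i^j(B_{1/8})\to2^n$ along a subsequence. This proves the second claim. ∎

**Proposition 5.2.** *For $\mu$-a.e. $x\in E$, we have $\sum_k\operatorname{Ex}(x,2^{-k})^2<\infty$, where the sum is over all large $k$.*

*Proof.* By (5.1), Lemma 5.1 and (3.1), it suffices to prove that $\sum_k\delta(x,2^{-k})^2<\infty$ for $\mu$-a.e. $x\in E$.

For $N\in\mathbb N$, let $G_N$ be the set of typical points $z$ such that
$$\mu(B(z,s))+s^{n-1}\sup_{B(z,s)}(u_1+u_2)\le N\Big(\frac sr\Big)^{n-1/2}\mu(B(z,r))\qquad(0<s\le r\le1/N).\tag{5.4}$$
By Lemmas 3.1 and 5.1, every typical point lies in some $G_N$. Fix $N$ and write $G=G_N$.

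*Step 1: a square function.* By the one-third trick, there are finitely many dyadic lattices of half-open cubes such that each ball $B(x,r)$ lies in a cube of side at most $Cr$ from one of them. Fix one lattice, and consider only cubes of side at most $1$.

Let $\mathcal D_k(Q)$ be the $k$-th generation of descendants of $Q$. Let $h_Q$ be the $\mu$-mean of $h$ on $Q$. Let $\mathcal M$ be the family of maximal cubes disjoint from $G$. Define $p(Q)\ge0$ by
$$p(Q)^2\mu(Q)=\sum_{k\ge1}2^{-k/4}\sum_{P\in\mathcal D_k(Q)}|h_P-h_Q|^2\mu(P)+\sum_{k\ge1}2^{-k/2}\sum_{P\in\mathcal D_k(Q)\cap\mathcal M}\mu(P),$$
with $h_Q=p(Q)=0$ when $\mu(Q)=0$.

By orthogonality of martingale differences,
$$\sum_Q\sum_{P\in\mathcal D_k(Q)}|h_P-h_Q|^2\mu(P)\le k\|h\|_{L^2(\mu)}^2 .$$
The cubes of $\mathcal M$ are disjoint and $\mu$ is finite. Hence $\sum_Qp(Q)^2\mu(Q)<\infty$, and so $\sum_{Q\ni x}p(Q)^2<\infty$ for $\mu$-a.e. $x$.

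It remains to prove the following: if $x\in G$, $r$ is small, and $Q\supset B(x,r)$ has side at most $Cr$, then
$$\delta(x,r)\le C_x\,p(Q).\tag{5.5}$$
This suffices because each $Q$ is used for boundedly many dyadic values of $r$. From here on, $C_x$ may depend on $N$.

*Step 2: proof of (5.5).* By (T1) and the doubling in Lemma 5.1, $h_Q\to h(x)\in(0,1)$ as $r\to0$. We use (5.3) with $c=h_Q$.

Rescale so that $x=0$ and $r=1$, and normalize $\mu$ so that $\mu(Q)=1$. This does not change $p(Q)$. Let $u_i$ now denote a rescaled pair with $\varepsilon\le1$, and put $\sigma=(h-h_Q)\mu|_Q$. By (5.3) and doubling, it is enough to show that, for $f=\psi_0+\psi_1u_1+\psi_2u_2\in\mathcal F$,
$$\Big|\int\psi_0\,d\sigma\Big|\le C_x\,p(Q)\|\nabla f\|_2+C_x\,p(Q)^2.\tag{5.6}$$

Let $\mathcal T_k$ be the set of $P\in\mathcal D_k(Q)$ whose parent $\hat P$ meets $G$. For $P\in\mathcal T_k$, apply (5.4) at a point of $\hat P\cap G$. Together with (5.2) and doubling at $x$, this gives
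$$\mu(P)\le C_x2^{-k(n-1/2)},\qquad\sup_Pu_i\le C_x2^{-k/2}.\tag{5.7}$$
Let $f_P$ be the *Lebesgue* mean of $f$ on $P$. By (5.7) and Poincaré's inequality, for $P\in\mathcal T_k$,
$$\sup_P|f_P-\psi_0|\le C_x2^{-k/2},\qquad|f_P-f_{\hat P}|\le C2^{k(n-1)/2}\|\nabla f\|_{L^2(\hat P)}.\tag{5.8}$$

For $J\ge1$, the cube $Q$ is partitioned by $\mathcal T_J$ and the families $\mathcal T_k\cap\mathcal M$ with $k<J$. The function
$$f^{(J)}=f_Q+\sum_{k=1}^J\sum_{P\in\mathcal T_k}(f_P-f_{\hat P})\mathbf 1_P$$
equals $f_P$ on each cube $P$ of this partition. Since $|\sigma|\le\mu$, the first bound in (5.8) gives
$$\int|f^{(J)}-\psi_0|\,d|\sigma|\le C_x\big(p(Q)^2+2^{-J/2}\big).$$

Also $\sigma(Q)=0$ and $\sigma(P)=(h_P-h_Q)\mu(P)$. By (5.7), (5.8) and Cauchy–Schwarz,
$$\begin{aligned}\Big|\int f^{(J)}d\sigma\Big|&\le C\|\nabla f\|_2\sum_k\Big(\sum_{P\in\mathcal T_k}2^{k(n-1)}\mu(P)^2|h_P-h_Q|^2\Big)^{1/2}\\&\le C_x\|\nabla f\|_2\sum_k2^{-k/4}\Big(\sum_{P\in\mathcal D_k(Q)}|h_P-h_Q|^2\mu(P)\Big)^{1/2}\\&\le C_x\,p(Q)\|\nabla f\|_2 .\end{aligned}$$
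Letting $J\to\infty$ proves (5.6). ∎

**Proposition 5.3.** *We have $\mu|_E\ll\mathcal H^n$. For $\mu$-a.e. $x\in E$ there is $e$ such that (1.2) holds for every $\gamma\in(0,1)$. In particular,*
$$(\omega_1\wedge\omega_2)|_S\ll\mathcal H^n|_{W\cap S}.$$

*Proof.* Let $x$ be typical and satisfy the conclusion of Proposition 5.2. Choose rescaled pairs at $(x,2^{-k})$ and unit vectors $e_k$ with $\sum\varepsilon_k^2<\infty$.

By Lemma 4.1(b), $b_k\to0$ and $\mu_1^k(B_{1/4})\ge c$ for large $k$. So Lemma 4.1(a) gives
$$\alpha_{\omega_1}(x,r)\le C\big(\varepsilon_k+\operatorname{osc}(x,2^{-k})\big)\qquad(2^{-k-2}\le r\le2^{-k-1}).$$
By Lemma 5.1, Theorem A now applies to a Borel subset of $E$ of full measure. Thus $\omega_1|_E\sim\mu|_E$ is absolutely continuous with respect to $\mathcal H^n$ and is carried by a rectifiable set.

Consequently, for $\mu$-a.e. $x\in E$, the measures $r^{-n}\omega_1(x+r\,\cdot)$ converge to a positive multiple of $\mathcal H^n|_{V_x}$ for some hyperplane $V_x$. By Lemma 4.1(b), every limit point of $(e_k)$ is normal to $V_x$.

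The same lemma shows that, inside $B_1$, the set $2^k(\Omega_1-x)$ differs from $\{y\cdot e_k>0\}$ by a set of measure $o(1)$. Comparing $k$ with $k+1$ gives $|e_{k+1}-e_k|\to0$. So $e_k$ converges to one of the two normals, which we call $e$.

Fix $\gamma$ and put
$$F_k=\{y\in\Gamma(e,\gamma):\ \tfrac14\le|y|\le\tfrac12,\ x+2^{-k}y\notin\Omega_1\}.$$
For large $k$ we have $\ell_k\ge\gamma/8$ on $F_k$. The quasicontinuous representative of $u_1^k$ vanishes quasi-everywhere on $F_k$ [HKM, Chapter 4]. So
$$-w_k=\ell_k-u_1^k+u_2^k\ge\gamma/8\quad\text{quasi-everywhere on }F_k .$$
Multiplying by a cutoff and using the variational characterization of capacity, we get
$$\operatorname{Cap}(F_k)\le C\gamma^{-2}\|w_k\|^2_{W^{1,2}(B_1)}\le C\gamma^{-2}\varepsilon_k^2 .$$
This is summable, so $(x+\Gamma(e,\gamma))\setminus\Omega_1$ is thin at $x$. The argument for $\Omega_2$ is symmetric. ∎

## 6. The converse

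We use the following consequence of Sobolev's inequality:
$$|F|\le Cr^2\operatorname{Cap}(F)\qquad\text{for compact }F\subset\overline B(x,r).\tag{6.1}$$
In particular, a set that is thin at $x$ has Lebesgue density zero at $x$.

**Lemma 6.1.** *$W$ is a countable union of Borel sets $W'$ with the following property. One cone $\Gamma(e,\gamma)$ satisfies (1.2) at all points of $W'$, and $W'$ lies in the graph over $e^\perp$ of a compactly supported Lipschitz function.*

*Proof.* Countably many cones suffice in the definition of $W$. Fix one of them, $\Gamma$. By outer regularity of capacity, each term of the two Wiener series is upper semicontinuous in $x$. So the set where (1.2) holds for $\Gamma$ is Borel.

Given $\eta>0$, split this set into countably many Borel pieces so that each piece has diameter less than some $r_0$, and on that piece
$$|B(x,r)\cap(x+\Gamma)\setminus\Omega_1|+|B(x,r)\cap(x-\Gamma)\setminus\Omega_2|\le\eta r^d\qquad(r\le r_0).$$

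Let $\Gamma'$ be a strictly narrower cone with the same axis. Suppose $x\ne x'$ lie in one piece and $x'-x\in\Gamma'$. The ball of radius $c_\Gamma|x-x'|$ about their midpoint lies in $(x+\Gamma)\cap(x'-\Gamma)$. If $\eta$ is small, each of the disjoint sets $\Omega_1,\Omega_2$ occupies more than half of this ball, which is impossible.

So each piece is a Lipschitz graph over a bounded subset of $e^\perp$. Extend the function to one with compact support. ∎

**Proposition 6.2.** *$\mathcal H^n|_{W\cap S}\ll\omega_i$ for $i=1,2$.*

The sawtooth region and the regularized distance below are standard tools; see [KP]. For the use of antisymmetric corrections, compare [F].

*Proof.* By symmetry take $i=1$. Write $u,A,\Omega$ for $u_1,A_1,\Omega_1$, and put $A=I$ outside $\Omega$.

If the claim fails, there are a set $W'$ as in Lemma 6.1 and a compact $K\subset W'\cap S$ with $\mathcal H^n(K)>0$ and $\omega_1(K)=0$. Let $\Gamma$ be the cone of $W'$. Use coordinates $y=(z,s)\in\mathbb R^n\times\mathbb R$ in which $e=(0,1)$ and the graph is $s=\varphi(z)$. In this proof, constants may depend on all these fixed data.

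*Step 1: reductions.* Since $\omega_1(K)=0$, the density theorem [M, Theorem 6.9] gives $\omega_1(B(x,r))=o(r^n)$ for $\mathcal H^n$-a.e. $x\in K$. The set $\Omega_2\subset\{u=0\}$ has positive lower density at each $x\in K$. So Lemma 2.1(b) gives $\sup_{B(x,r)}u=o(r)$ for a.e. $x\in K$. By Egorov's theorem we may shrink $K$ so that
$$\sup_{x\in K}\ \sup_{B(x,r)}u=o(r)\qquad(r\to0).\tag{6.2}$$

We may also assume that $\sum_{k\ge0}J_k$ is bounded on $K$, where
$$J_k(x)=\operatorname{osc}_1(x,2^{-k})^2+2^{k(n-1)}\operatorname{Cap}\big(\overline B(x,2^{-k})\cap(x+\Gamma)\setminus\Omega\big).$$

Let $K_0\subset\mathbb R^n$ be the projection of $K$. By Lebesgue's density theorem, there is a compact $Z\subset K_0$ with $|Z|>0$ such that $|K_0\cap B(z,r)|\ge cr^n$ for all $z\in Z$ and $r\le1$. We will show that $|Z|=0$.

*Step 2: a sawtooth region.* Let $\zeta$ be a standard mollifier on $\mathbb R^n$. Put $\Phi(z,\rho)=L\rho+(\zeta_\rho*\varphi)(z)$, with $L$ so large that $\partial_\rho\Phi\ge1$. The map $(z,\rho)\mapsto(z,\Phi(z,\rho))$ is a smooth bi-Lipschitz map of the upper half-space onto $U=\{s>\varphi(z)\}$. Through it we regard $\rho$ as a function on $U$. Then
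$$\rho\approx s-\varphi(z),\qquad\partial_s\rho\ge c,\qquad|\nabla\rho|+\rho|\nabla^2\rho|\le C,\qquad\int_U\rho|\nabla^2\rho|^2<\infty.\tag{6.3}$$
For the second derivative bounds, note that $|\nabla^2\rho|\le C|\nabla^2\Phi|$. Each second derivative of $\Phi$ has the form $\rho^{-1}\Psi_\rho*\nabla\varphi$, with $\Psi\in C_c^\infty$ of mean zero. Since $\nabla\varphi\in L^2\cap L^\infty$, the pointwise bound follows, and the integral bound follows from Plancherel's theorem.

For small fixed $\kappa,\rho_*>0$, set
$$T=\{(z,s)\in U:\ \operatorname{dist}(z,Z)\le\kappa\rho,\ \rho\le\rho_*\}.$$
Each point of $T$ is within $C\rho$ of $K$, so we may assume $p_1\notin\overline T$.

Cover $T$ by balls $B^j=B(y_j,r_j)$, $j\ge1$, where $y_j=(z_j,s_j)\in T$, $r_j=\kappa\rho(y_j)$, and the balls $\frac15B^j$ are disjoint. For small $\kappa$, the balls $4B^j$ form a locally finite family in $U$, and $\rho(y_j)/2\le\rho\le2\rho(y_j)$ on $4B^j$. Put
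$$\gamma_j=\inf_{\bar A}\ r_j^{-d}\int_{4B^j}|A-\bar A|^2+r_j^{1-n}\operatorname{Cap}\big(\overline{4B^j}\setminus\Omega\big).$$

The set $K_j=\{(z,\varphi(z))\in K:|z-z_j|\le2r_j\}$ satisfies $\mathcal H^n(K_j)\ge cr_j^n$. If $\kappa$ and $\rho_*$ are small, there is $k(j)\ge0$ with $2^{-k(j)}\approx r_j$ such that
$$\overline{4B^j}\subset(x+\Gamma)\cap B(x,2^{-k(j)})\qquad\text{for all }x\in K_j .$$
Using (6.1) on $\overline{4B^j}\setminus\Omega$, we get $\gamma_j\le CJ_{k(j)}(x)$ for $x\in K_j$. For given $x$ and $k$, only boundedly many $j$ have $x\in K_j$ and $k(j)=k$. Therefore
$$\sum_j\gamma_jr_j^n\le C\int_K\sum_kJ_k\,d\mathcal H^n<\infty.\tag{6.4}$$

*Step 3: an approximate solution.* For $y\in U$, let $\tilde A(y)$ be the mollification of $A$ at $y$ with radius $\kappa\rho(y)$. This matrix is smooth and elliptic, and $\rho|\nabla\tilde A|\le C$. If $\bar A_j$ is the mean of $A$ on $4B^j$, then
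$$|\tilde A-\bar A_j|+\rho|\nabla\tilde A|\le C\gamma_j^{1/2}\qquad\text{on }B^j .$$
By (6.3) and (6.4), the bounded function
$$\mathcal E=|A-\tilde A|+\rho|\nabla\tilde A|+\rho|\nabla^2\rho|$$
satisfies $\int_T\mathcal E^2/\rho<\infty$.

Define
$$a=\frac{\partial_s\rho}{\tilde A\nabla\rho\cdot\nabla\rho},\qquad t=a\rho,\qquad b=a\tilde A\nabla\rho-e,\qquad\Sigma=\frac{b\,(\nabla\rho)^T-(\nabla\rho)\,b^T}{|\nabla\rho|^2}.$$
Then $t\approx\rho$ and $b\cdot\nabla\rho=0$, so $\Sigma\nabla\rho=b$.

Let $X$ be the vector field obtained by adding to $e$ the row-wise divergence of $\rho\Sigma$. Since $\Sigma$ is antisymmetric, $\operatorname{div}X=0$. Also $X=a\tilde A\nabla\rho+O(\rho|\nabla\Sigma|)$, and $\rho(|\nabla a|+|\nabla\Sigma|)\le C\mathcal E$. Hence
$$|X|\le C,\qquad Y:=A\nabla t-X=O(\mathcal E),\qquad X\cdot\nabla\rho=\partial_s\rho+O(\mathcal E).\tag{6.5}$$

*Step 4: cutting out the complement of $\Omega$.* By the definition of capacity, truncation, a cutoff and Sobolev's inequality, there are Lipschitz functions $0\le g_j\le1$, supported in $2B^j$ and equal to $1$ near $\overline{B^j}\setminus\Omega$, such that
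$$\int\big(r_j|\nabla g_j|^2+g_j^2/r_j\big)\le C\gamma_jr_j^n+2^{-j}.$$
The function $g=\sup_{j\ge1}g_j$ is locally Lipschitz in $U$. By (6.4), $\int_U(\rho|\nabla g|^2+g^2/\rho)<\infty$. Put
$$g_0=\min\Big\{1,\Big(\frac{2\operatorname{dist}(z,Z)}{\kappa\rho}-1\Big)^+\Big\},\qquad\xi=(1-g_0)(1-g^2).$$

We have $|\nabla g_0|\le C/\rho$, and $\nabla g_0$ vanishes a.e. outside $\{\kappa\rho/2\le\operatorname{dist}(z,Z)\le\kappa\rho\}$. For each $z$, this set has $d\rho/\rho$-measure at most $\log2$. Also $|\nabla\xi|\le|\nabla g_0|+2g|\nabla g|$. It follows that
$$H:=|\nabla\xi|+\rho|\nabla\xi|^2+\frac{\mathcal E^2+g^2}{\rho}\in L^1(T).\tag{6.6}$$

*Step 5: testing the equation.* Let $\lambda>0$ and $0<\epsilon<\rho_0<\rho_*/2$. The constants below do not depend on these three parameters. Define two cutoff functions of $\rho$:

- $\chi_0$ is $0$ for $\rho\le\epsilon^2$, is $1$ for $\rho\ge\epsilon$, and is affine in $\log\rho$ in between;
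- $\chi_1$ is $1$ for $\rho\le\rho_0$, is $0$ for $\rho\ge2\rho_0$, and is affine in between.

Then $\eta=\xi\chi_0\chi_1$ is Lipschitz, with compact support contained in $T\cap\Omega$. Put
$$f=\Big(1-\frac u{\lambda t}\Big)^+\in[0,1].$$

Test $\operatorname{div}(A\nabla u)=0$ with $\eta^2f$. On $\{f>0\}$ we have $\nabla u=\lambda((1-f)\nabla t-t\nabla f)$, and on $\{f=0\}$ the gradient of the test function vanishes a.e. So
$$\int\big((1-f)(X+Y)-tA\nabla f\big)\cdot\nabla(\eta^2f)=0 .$$
Since $\operatorname{div}X=0$, we have $\int X\cdot\nabla\big(\eta^2(f-f^2/2)\big)=0$. The term containing $X$ therefore equals $-\frac12\int f^2X\cdot\nabla(\eta^2)$. By ellipticity and Young's inequality,
$$\begin{aligned}\frac12\int f^2X\cdot\nabla(\eta^2)&=\int\big((1-f)Y-tA\nabla f\big)\cdot(\eta^2\nabla f+2f\eta\nabla\eta)\\&\le C\int\Big(\rho f^2|\nabla\eta|^2+\frac{\eta^2\mathcal E^2}\rho\Big).\end{aligned}$$

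Expand $\nabla\eta$, and use $\int_T\rho|\nabla\chi_0|^2\le C/|\log\epsilon|$. This gives
$$\int_T f^2\xi^2X\cdot\nabla(\chi_0^2)\le C\int_{T\cap\{\rho\le2\rho_0\}}H+\frac C{\rho_0}\int_{T\cap\{\rho_0\le\rho\le2\rho_0\}}f^2\xi^2+\frac C{|\log\epsilon|}.\tag{6.7}$$

We bound the left side from below. Note that $0\le(\chi_0^2)'\le2/(\rho|\log\epsilon|)$. By (6.5), (6.6) and Cauchy–Schwarz, the left side equals
$$\int_Tf^2\xi^2\,\partial_s(\chi_0^2)+O(|\log\epsilon|^{-1/2}).$$
This integrand is nonnegative, so we may restrict the integral to $z\in Z$. There $g_0=0$, so $\xi^2\ge1-2g^2$. Moreover $\int\partial_s(\chi_0^2)\,ds=1$ for each $z$, and $\int_Tg^2\,\partial_s(\chi_0^2)\le C/|\log\epsilon|$. By (6.2), $f\to1$ uniformly on $T$ as $\rho\to0$.

Hence the left side of (6.7) has lower limit at least $|Z|$ as $\epsilon\to0$, and
$$|Z|\le C\int_{T\cap\{\rho\le2\rho_0\}}H+\frac C{\rho_0}\int_{T\cap\{\rho_0\le\rho\le2\rho_0\}}f^2\xi^2 .$$

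Now let $\lambda\to0$. Since $u>0$ in $\Omega$ and $\xi=0$ on $T\setminus\Omega$, the last integral tends to $0$ by dominated convergence. Finally let $\rho_0\to0$. By (6.6), $|Z|=0$, a contradiction. ∎

**Proof of Theorem 1.** Combine Lemma 6.1 with Propositions 5.3 and 6.2. ∎

## 7. Sharpness: proof of Theorem 3

Singular elliptic measures were constructed in [CFK] and [MM]. The role of the square Dini condition in the one-phase problem is classical [CFK, FJK], and (i) is a variant of those examples. We use the quasiconformal method of [CFK]. A complex Riesz product gives (ii) by the same computation.

**The map.** Let $a_j=c_0\vartheta(8^{-j})$, with $c_0>0$ small. Then $(a_j)$ is nonincreasing, $\sum a_j^2=\infty$, and $\sum_{l\le j}4^la_l\le C4^ja_j$.

Take $\tau=1$ for (i) and $\tau=\mathrm i$ for (ii). Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $t\ne0$, define
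$$k(s,t)=\prod_{l\ge1}\big(1+\tau a_l\chi(4^l|t|)\cos4^ls\big),\qquad F(s+\mathrm it)=\int_0^sk(\sigma,t)\,d\sigma+\mathrm it\,k(s,t).$$

Suppose $4^{-j}\le|t|\le4^{1-j}$ with $j\ge1$. Put $N=4^j$ and $P(s)=\prod_{l<j}(1+\tau a_l\cos4^ls)$. Then
$$k=P(s)\big(1+\tau a_j\chi(N|t|)\cos Ns\big),\qquad2^{-j}\le|k|\le(3/2)^j,\qquad|t||\nabla k|\le Ca_j|k| .$$

Since $P$ is even and has frequencies at most $N/3$, differentiation in $s$ verifies that
$$\int_0^sP(\sigma)\cos N\sigma\,d\sigma=\frac1{2\mathrm i}\int_0^\infty\big(P(s+\mathrm iy)e^{\mathrm iNs}-P(s-\mathrm iy)e^{-\mathrm iNs}\big)e^{-Ny}\,dy .$$
Applying $|\cos(\alpha+\mathrm i\beta)-\cos\alpha|\le e^{|\beta|}-1$ to each factor gives $|P(s\pm\mathrm iy)|\le|P(s)|e^{Ny/3}$. So the integral has modulus at most $3|P(s)|/(2N)$. It follows that
$$|\partial_sF-k|+|\partial_tF-\mathrm ik|\le Ca_j|k|.\tag{7.1}$$

In particular $|\nabla F|\le C|t|^{-1/3}$ for $|t|\le1$. Since $k$ is even in $t$ and $tk\to0$, the map $F$ extends continuously across $\mathbb R$ and belongs to $W^{1,2}_{\rm loc}$. By (7.1) it is quasiregular.

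The difference $F-\mathrm{id}$ is $2\pi$-periodic in $s$ and vanishes for $|t|\ge1$, so it is bounded. Thus $F$ is proper and has degree one. By Stoïlow factorization [AIM], it is a quasiconformal homeomorphism of $\mathbb C$.

On the disc of radius $|t|/2$ about $s+\mathrm it$, we have $DF=k(s,t)(I+O(c_0))$. The image of this disc therefore contains the disc of radius $|tk|/4$ about $F(s+\mathrm it)$. Hence
$$\operatorname{dist}(F(s+\mathrm it),F(\mathbb R))\ge|t\,k(s,t)|/4\ge8^{-j}/4 .\tag{7.2}$$

**The operator.** Put $A_0=(DF\,DF^T/\det DF)\circ F^{-1}$ off $F(\mathbb R)$, and $A_0=I$ on $F(\mathbb R)$. On $\mathbb C\times\mathbb R^{n-1}$, let
$$A=A_0\oplus I,\qquad\Omega_1=F(\{t>0\})\times\mathbb R^{n-1},\qquad\Omega_2=F(\{t<0\})\times\mathbb R^{n-1}.$$
These domains are NTA, because $F(\mathbb R)$ is a quasiline. For small $c_0$, (7.1) and (7.2) give $|A-I|\le\vartheta(\operatorname{dist}(\cdot,\partial\Omega_1))$. So $A$ is continuous.

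Let $v=\operatorname{Im}F^{-1}$, viewed as a function on $\mathbb R^d$. Let $m$ be the image under $F$ of Lebesgue measure on $\mathbb R$. A change of variables gives
$$\operatorname{div}(A\nabla v^\pm)=m\times\mathcal L^{n-1}.$$
By the boundary comparison principle in NTA domains [K], the Green functions $u_1,u_2$ are locally comparable to $v^+,v^-$ near the boundary. Lemma 2.1(a),(b) and the doubling of $\omega_i$ then show that $\omega_i$ and $m\times\mathcal L^{n-1}$ give locally comparable masses to small balls centered on the boundary. Therefore
$$\omega_1\sim m\times\mathcal L^{n-1}\sim\omega_2 .$$

**Case (i).** Here $F(\mathbb R)=\mathbb R$, and $F|_{\mathbb R}$ is the primitive of the Riesz product $\prod(1+a_l\cos4^ls)$. This product is singular because $\sum a_l^2=\infty$ [Z, Chapter V, §7]. So $F$ maps a set of full measure onto a null set. Thus $m\perp\mathcal L^1$, and $\omega_i\perp\mathcal H^n$.

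**Case (ii).** Here $|P(s)|^2=\prod_{l<j}(1+a_l^2\cos^24^ls)$. The function $\cos^2\alpha+\cos^24\alpha$ has a positive minimum, $(a_l)$ is nonincreasing, and $\sum a_l^2=\infty$. So $|k(s,t)|\to\infty$ uniformly as $t\to0$.

By (7.2) and quasisymmetry, $|F(s+t)-F(s)|/|t|\to\infty$ uniformly. Hence $m\times\mathcal L^{n-1}$ gives mass $o(r^n)$ to balls of radius $r$, uniformly in the center. It therefore vanishes on every set of $\sigma$-finite $\mathcal H^n$ measure, and so does $\omega_i$. ∎
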